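# Counting partial Steiner triple systems by weighted iterative construction

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an asymptotic formula for the number of partial Steiner triple systems with $n$ labelled points and $m$ triples. It holds whenever at least $n^{1.66}$ pairs are left uncovered, whereas the earlier formulae known to us require $m=o(n^2)$. We also determine asymptotically the total number of partial Steiner triple systems on $n$ points.

We construct a system iteratively, with weights that cancel the bias of the greedy choice. Our main theorem shows that these weights are local: a configuration on $v$ points contributes $O(n^{2-v})$ to their logarithm. The weights can then be computed from the condition that the probabilities at each step sum to one.

## 1 Introduction

A *partial Steiner triple system*, or linear 3-uniform hypergraph, is a set of triples of $[n]$ that covers every pair at most once. We call it a *system* for short. Wilson [Wi] conjectured that, for admissible $n$, there are $((1+o(1))n/e^2)^{n^2/6}$ systems covering every pair. Linial and Luria [LL] proved the upper bound and Keevash [Ke1] the lower bound. Estimates on a logarithmic scale for partial systems appear in [GP, AK, Kw]. All of these leave an error that is exponential in a power of $n$.

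Formulae with relative error $o(1)$ have been confined to sparse systems. McKay and Tian [MT] used switchings to count systems with $m=o(n^{3/2})$ triples. Zhang [Zh] treated the binomial version of the problem by the cluster expansion. This gives a series when the expected number of triples is $o(n^2)$, and an explicit formula when it is $o(n^{8/5})$. We know of no asymptotic formula once a positive proportion of the pairs is covered, nor for the total number of systems. For Latin rectangles, the formula of Godsil and McKay [GM] was recently extended by Li [Li] to the analogous range of $o(n)$ rows. The unweighted greedy process is now understood very precisely [Ke2], but its output is not uniformly distributed.

**Weighted iterative construction.** Building on [BKS], Kryven, Versendaal and de Vries [KVV] count constrained graphs by constructing independent sets in a line graph. They cancel the bias of the construction by weights, and then read off the count from the sampling probabilities; our recursion can be phrased in similar terms. We use their idea of studying a fixed outcome through a random subset that retains each of its elements independently.

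Their theorem does not apply here, since our configuration space is not 2-uniform. Moreover, our weights must depend on the earlier choices. We therefore define the exact weights implicitly, prove that they are local, and solve for them. Independent thinning is what takes us far enough to reach the size of a typical system, which leaves about $n^{5/3}/2$ pairs uncovered.

**Structure of the paper and proof techniques.** Section 2 states the counting formulae. Section 3 introduces the process and its weights. Section 4 states the main theorem, Section 5 derives the formulae from it, and Section 6 proves it.

Several ingredients have antecedents elsewhere. Our basic recursion is a Kirkwood–Salsburg equation, and solving for ratios of counts is in the spirit of Liebenau and Wormald [LW]. The variance bound follows the Bochner method of [BCDP], with a least-eigenvalue condition as in [CCYZ]. That thinning lowers the fugacity is the principle of the field dynamics of [CFYZ]. The switching in Section 6.4 is Stinson's hill-climbing move [St]. We prove all of these ingredients in the form needed.

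## 2 Counting Partial Steiner Triple Systems

Write $M:=\binom n2$ and $(M)_k:=M(M-1)\cdots(M-k+1)$, and define
$$\varphi(\theta):=\frac\theta2-\frac{\theta^2}{12}-\frac12\log(1+\theta),$$
$$R(\theta):=\frac{\theta^4}{24}+\frac{5\theta^3}{36}-\frac{5\theta^2}{6}+\frac{7\theta}{4}-\frac{9\theta}{4(1+\theta)}+\frac{1-(1+\theta)^{-3}}{3}.$$

### 2.1 Systems with a given number of triples

**Theorem 2.1.** *Let $0\le 3m\le M-n^{1.66}$ and $\theta:=3m/M$. Uniformly in $m$, the number of systems on $[n]$ with $m$ triples is*
$$\bigl(1+O(n^{-1/7})\bigr)\,\frac{\binom n3^m}{m!}\,\frac{(M)_{3m}}{M^{3m}}\,\sqrt{1+\theta}\;\exp\bigl(n\varphi(\theta)+R(\theta)\bigr).$$

For $m=o(n^{3/2})$, this reduces to $\binom n3^m m!^{-1}\exp(-9m^2/n^2-18m^3/n^4+o(1))$, in agreement with [MT].

### 2.2 All systems

**Theorem 2.2.** *Let $p_0\in(0,1)$ solve $(n-2)p_0^3=1-p_0$. The number of systems on $[n]$ is*
$$\bigl(1+O(n^{-1/3})\bigr)\sqrt{\tfrac23}\;p_0^{-M}\exp\Bigl(-\tfrac23M(1-p_0)+n\varphi(1-p_0)+\tfrac{19}{72}\Bigr).$$

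**Remark 2.3.** Our results do not reach complete Steiner triple systems. The parity constraints at the points suggest that, for $n\equiv1,3\pmod 6$, their number is asymptotic to $2^{n-1}$ times the expression in Theorem 2.1 at $\theta=1$. This is only a conjecture. For $n=19$ and $n=21$, the conjectured value is within about one percent of $n!$ times the number of isomorphism classes found in [KÖ, HÖ].

## 3 The Configuration Space and the Weighted Process

We identify a graph with its edge set and a triple with its three pairs. We write $H+K$ for a union, $v(J)$ for the number of points covered by $J$, and $N_G(U)$ for the common neighbourhood of $U$ in $G$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every fixed $A$. Implicit constants may depend on fixed graphs and exponents, but not on the parameter $\lambda$ or the host graph $G$ below.

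### 3.1 The configuration space

**Definition 3.1 (Configuration space).** For $G\subset K_n$, the *configuration space* has the triangles of $G$ as its vertices, with two of them adjacent if they share an edge. Its independent sets are the systems in $G$. For a *fugacity* $\lambda>0$, the measure $\mathbb P_{G,\lambda}$ gives a system $S$ the probability $\lambda^{|S|}/Z(G,\lambda)$. The *leave* $L=L(S)$ consists of the edges of $G$ not covered by $S$.

Given its size, $S$ is uniform. Adding one triple gives, for any function $F$,
$$\mathbb E\sum_{T\in S}F(S-T,T)=\lambda\,\mathbb E\sum_{T\subset L}F(S,T).\tag{3.1}$$
For $H\subset G$, let $u(H):=\mathbb P(H\subset L)=Z(G-H,\lambda)/Z(G,\lambda)$. Let $e=vw\in G-H$. Distinguishing how $e$ is covered gives
$$u(H)=u(H+e)+\lambda\sum_{e\in T\subset G-H}u(H+T).\tag{3.2}$$
In particular, $u(H)\ge(1+\lambda n)^{-|H|}$. Our fugacities are at most $n$, so events that hold w.o.p. continue to do so after conditioning on $H\subset L$ for bounded $H$. For such $H$, equation (3.2) also gives
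$$\frac{u(H)}{u(H+e)}=1+\lambda\,\mathbb E\bigl(|N_L(v,w)|\;\big|\;H+e\subset L\bigr)+O(\lambda).\tag{3.3}$$

### 3.2 The iterative process

Now let $G=K_n$. Put $p:=u(e)$, $\theta:=1-p$ and $x:=1/(n-2)$. Then $\mathbb E|S|=M\theta/3$, and (3.2) with $H=\emptyset$ gives $\lambda u(T)=\theta x$. Define the *weight*
$$\rho(H,K):=\frac{u(H+K)}{u(H)u(K)}$$
if $H$ and $K$ are edge-disjoint, and $\rho(H,K):=0$ otherwise.

**Definition 3.2 (Weighted iterative process).** Start with $H=\emptyset$. While there is a pair $e\notin H$, pick one. With probability $p\rho(H,e)$, leave it uncovered and add it to $H$. For each $T\ni e$, with probability $\theta x\rho(H,T)$, add $T$ to the system and its pairs to $H$.

The probabilities along a run telescope, so the output has law exactly $\mathbb P_{K_n,\lambda}$. They sum to one at each step, because (3.2) can be rewritten as
$$p\,\rho(H,e)+\theta x\sum_{T\ni e}\rho(H,T)=1.\tag{3.4}$$

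### 3.3 Expanding the weights

A function $F$ on the subsets of a fixed finite set has unique *coefficients* $\hat F$ with $F(H)=\sum_{J\subset H}\hat F(J)$. Suppose that $F(\emptyset)=0$ and all coefficients are $o(1)$, and let $\Psi(z)=\sum_k\psi_kz^k$ be analytic at $0$. Multiplying out gives, for $J\neq\emptyset$,
$$\widehat{\Psi(F)}(J)=\sum_{k\ge1}\psi_k\sum_{J_1\cup\dots\cup J_k=J}\ \prod_{i}\hat F(J_i).\tag{3.5}$$
Every cover of $J$ has a subcover with at most $|J|$ sets, so the tail is dominated by a geometric series. Hence the terms with $k\ge k_0$ sum to $O(\max\prod_i|\hat F(J_i)|)$, where the maximum is over covers by at least $k_0$ non-empty sets.

Let $\kappa:=\widehat{\log u}$. By symmetry, $\kappa(J)$ depends only on the isomorphism type of $J$. For edge-disjoint $H$ and $K$,
$$\log\rho(H,K)=\sum_{\emptyset\ne H'\subset H}\ \sum_{\emptyset\ne K'\subset K}\kappa(H'+K').\tag{3.6}$$

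Fix $J$ with $v(J)\ge3$ and an edge $e\in J$, and put $J^\circ:=J-e$. Call a triple through $e$ *inner* if its third point is covered by $J$. Let $T_0$ be a triple through $e$ that is not inner. Regard (3.4) as an identity in $H\subset J^\circ$, and take the coefficient at $J^\circ$:
$$p\,\hat\rho(J^\circ,e)+\theta\bigl(1-(v(J)-2)x\bigr)\hat\rho(J^\circ,T_0)+\theta x\sum_{T\text{ inner}}(-1)^{|J^\circ\cap T|}\hat\rho(J^\circ\setminus T,T)=0.\tag{3.7}$$
Here the hat refers to the first argument. The signs come from the indicator of $H\cap T=\emptyset$.

We expand the first two terms by (3.5) and (3.6). Without the factor $1-(v(J)-2)x$, their linear part is
$$p\,\kappa(J)+\theta\sum_{\emptyset\ne K\subset T_0}\kappa(J^\circ+K)=(1+j\theta)\kappa(J)+\theta\sum_{J'}\kappa(J').\tag{3.8}$$
Here $j$ is the number of ends of $e$ that have degree one in $J$. The last sum is over the *successors* of $J$, meaning the graphs $J^\circ+K$ with $v(J)+1$ points. Indeed, $J^\circ+K$ fails to be a successor only if $K=\{e\}$, or if $K$ is a single edge that misses an end of $e$ of degree one. In both cases $J^\circ+K\cong J$.

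## 4 Main Results

In this section $G=K_n$ and $0<\lambda\le n^{0.021}$. Throughout the paper, $c:=0.004$. Our main theorem says that the weights are local.

**Theorem 4.1.** *For every fixed graph $J$ with $v(J)\ge3$, we have $\kappa(J)=O(n^{2-v(J)})$.*

The secondary theorem describes the leave. It is the starting point for the proof of Theorem 4.1.

**Theorem 4.2.** *We have $p=\Theta(\min\{1,(\lambda n)^{-1/3}\})$. For any $U,W\subset[n]$ with $|U|\in\{1,2\}$ and $|W|=\Omega(n)$, w.o.p.*
$$|N_L(U)\cap W|=(1+O(n^{-c}))\,p^{|U|}|W|.$$

## 5 Applying the Main Results to Counting Systems

### 5.1 Solving for the weights

Let $a$ and $b$ be the values of $\kappa$ on the two-edge path and on the triangle, and put $\sigma:=\theta/(1+\theta)$. Apply (3.4) with $H+e$ equal to each of these two graphs. One triple through $e$ shares an edge with $H$, and the other $n-3$ have equal weights. By (3.6),
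$$p\exp(a)+\theta(1-x)\exp(2a+X_1)=1,$$
$$p\exp(2a+b)+\theta(1-x)\exp(4a+b+X_2)=1,\tag{5.1}$$
where
$$X_1=\kappa_{\rm match}+\kappa_{\rm star}+2\kappa_{\rm path}+\kappa_{\rm paw},$$
$$X_2=2\kappa_{\rm match}+2\kappa_{\rm star}+6\kappa_{\rm path}+\kappa_{\rm cycle}+4\kappa_{\rm paw}+\kappa_{\rm diamond}.$$
These are the values of $\kappa$ on the four-point graphs in the table below. Theorem 4.1 and (5.1) give $a=\sigma x+O(x^2)$ and $b=-\theta x+O(x^2)$.

Now let $v(J)=4$, and let $y,z$ be the points of $J$ outside $e$. Let $k_y$ be the number of edges of $J$ from $y$ to $e$, let $d_y$ be the degree of $y$, and define $k_z,d_z$ likewise. We evaluate (3.7) up to $O(x^3)$ using Theorem 4.1. Put
$$f_1=\sigma,\quad f_2=-\theta,\qquad g_1=2\sigma,\quad g_2=-\theta,\quad g_3=0.$$
For a set of $k$ edges from one outside point to $e$, the coefficient of $\log\rho(\cdot,e)$ is $f_kx+O(x^2)$. For a set of $k$ edges from one outside point to a triple $T$, the coefficient of $\log\rho(\cdot,T)$ is $g_kx+O(x^2)$.

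Successors are negligible. The only non-negligible cover in the first two terms of (3.7) splits $J^\circ$ into its edges at $y$ and its edges at $z$, and this requires $yz\notin J$. The two inner triples have third points $y$ and $z$. Thus
$$\frac{(1+j\theta)\kappa(J)}{x^2}=-\mathbf 1_{yz\notin J}\bigl(pf_{k_y}f_{k_z}+\theta g_{k_y}g_{k_z}\bigr)-\theta\bigl((-1)^{k_y}g_{d_z}+(-1)^{k_z}g_{d_y}\bigr)+O(x).$$
This gives the following values.

| $J$ | $j$ | $k_y,k_z$ | $yz\in J$ | $\kappa(J)/x^2$, up to $O(x)$ |
|---|---|---|---|---|
| matching with two edges | 2 | 0, 0 | yes | $d:=-4\theta\sigma/(1+2\theta)$ |
| star with three edges | 1 | 1, 1 | no | $(3+\theta)\sigma^2/(1+\theta)$ |
| path with three edges | 0 | 1, 1 | no | $(3+\theta)\sigma^2$ |
| 4-cycle | 0 | 1, 1 | yes | $-2\theta^2$ |
| paw (triangle with a pendant edge) | 1 | 1, 1 | yes | $-2\theta\sigma$ |
| diamond ($K_4$ minus an edge) | 0 | 2, 1 | yes | $\theta^2$ |

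Hence $X_i=\xi_ix^2+O(x^3)$, with
$$\xi_1=d+\frac{\theta^2(7+5\theta)}{(1+\theta)^3},\qquad \xi_2=2d+\frac{\theta^2(15+7\theta-5\theta^2-\theta^3)}{(1+\theta)^3}.$$
Write $a=\sigma x+a_2x^2+O(x^3)$ and $b=-\theta x+b_2x^2+O(x^3)$. The second-order terms of (5.1) give
$$(1+\theta)a_2=-\tfrac12p\sigma^2-\theta(2\sigma^2-2\sigma+\xi_1),$$
$$2(1+\theta)a_2+b_2=-\tfrac12p(2\sigma-\theta)^2-\theta\bigl(\tfrac12(4\sigma-\theta)^2-(4\sigma-\theta)+\xi_2\bigr).$$
Since $3\sigma-\theta=6\varphi'(\theta)$, we obtain
$$3a+b=6\varphi'(\theta)x+\psi(\theta)x^2+O(x^3),\tag{5.2}$$
where
$$\psi(\theta):=\frac{12\theta^3}{(1+\theta)^2(1+2\theta)}+\frac{\theta^2(8-38\theta-31\theta^2+14\theta^3+13\theta^4+2\theta^5)}{2(1+\theta)^4}.$$
Partial fractions give
$$\frac{\psi}{6}=R'-\varphi'+\frac1{2(1+\theta)}-\frac1{1+2\theta}.\tag{5.3}$$

### 5.2 The partition function

The density $\theta$ is smooth and strictly increasing in $\lambda$. Define
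$$\Phi(\theta):=\log Z(K_n,\lambda)-\tfrac13M\theta\log\lambda.$$
Then $\Phi(0+)=0$ and $\Phi'(\theta)=-\frac13M\log\lambda$. Since $\lambda u(T)=\theta x$,
$$\log\lambda=\log(\theta x/p^3)-(3a+b).\tag{5.4}$$
We integrate using (5.2) and (5.3), together with $2Mx=n+1+O(1/n)$ and $2Mx^2=1+O(1/n)$. For $\lambda\le n^{0.021}$, this gives
$$\Phi(\theta)=\Phi_0(\theta)+n\varphi(\theta)+R(\theta)+\frac12\log\frac{1+\theta}{1+2\theta}+O(1/n),\tag{5.5}$$
where
$$\Phi_0(\theta):=\tfrac13M\theta\bigl(1-\log(\theta x)\bigr)-M(\theta+p\log p).$$

### 5.3 All systems: Proof of Theorem 2.2

At $\lambda=1$ we have $\log Z=\Phi(\theta)$. Put $\theta_0:=1-p_0$. By (5.4), $\log(\theta x/p^3)=O(1/n)$, and this logarithm vanishes at $\theta_0$. Hence $|\theta-\theta_0|=O(p_0/n)$, and $\Phi_0'=O(n)$ between $\theta$ and $\theta_0$. Replacing $\theta$ by $\theta_0$ in (5.5) therefore costs $O(p_0)=O(n^{-1/3})$.

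Finally, $\Phi_0(\theta_0)=-\frac23M\theta_0-M\log p_0$ and $R(\theta_0)=R(1)+O(p_0)$, with $R(1)=19/72$. ∎

### 5.4 Given size: Proof of Theorem 2.1

If $m\le\sqrt n$, then both the count and the formula equal $(1+O(1/n))\binom n3^m/m!$. Otherwise choose $\lambda$ with $\mathbb E|S|=m$. Then $p\ge n^{-0.34}$, so $\lambda\le n^{0.021}$ by Theorem 4.2. The required count is $\exp(\Phi(\theta))\,\mathbb P(|S|=m)$.

By Stirling's formula,
$$\frac{\binom n3^m}{m!}\frac{(M)_{3m}}{M^{3m}}=(1+O(n^{-1/2}))\frac{\exp(\Phi_0(\theta))}{\sqrt{2\pi mp}}.$$
In view of (5.5), it remains to prove the following lemma.

**Lemma 5.1.** *With $V:=mp/(1+2\theta)$, we have $\mathbb P(|S|=m)=(1+O(n^{-1/7}))(2\pi V)^{-1/2}$.*

*Proof.* For a pair or triple $K$, let $\eta_K:=\mathbf 1_{K\subset L}/u(K)-1$. Let $\zeta_T:=\eta_T-\sum_{e\in T}\eta_e$, and let $\zeta$ be the average of $\zeta_T$ over all triples. We first show that
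$$\mathbb E\zeta^2=O((np)^{-3}).\tag{5.6}$$
Let $K$ be $T$ or one of its pairs, and let $K'$ be $T'$ or one of its pairs. Then $\mathbb E\,\eta_K\eta_{K'}=u(K+K')/(u(K)u(K'))-1$. Theorem 4.1 gives the following estimates.

- If $T$ and $T'$ have no common point, this is $|K||K'|\kappa_{\rm match}+O(n^{-3})$, where $|K|$ counts edges.
- If they have one common point, it is $a$ times the number of adjacent pairs of edges in $K\times K'$, plus $O(n^{-2})$.
- If they have one common edge $e$, it is $(1/p-1)\mathbf 1_{e\in K}\mathbf 1_{e\in K'}+O(1/(np))$.

Each main term is additive over the edges of $K$ and of $K'$, so it cancels in $\mathbb E\,\zeta_T\zeta_{T'}$. Also $\mathbb E\zeta_T^2=O(p^{-3})$. These four cases make up proportions $O(1)$, $O(n^{-1})$, $O(n^{-2})$ and $O(n^{-3})$ of the pairs $(T,T')$. This proves (5.6).

Let $Y:=|S|-m$, and let $Q$ be the number of triangles in $L$. We have $\lambda\,\mathbb EQ=m$ and $|L|=Mp-3Y$, so
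$$\lambda Q=m-3\theta Y/p+m\zeta.$$
By (3.1), $\mathbb E\,(m+Y)g(Y)=\lambda\,\mathbb E\,Qg(Y+1)$ for any function $g$. With $\Delta g(y):=g(y+1)-g(y)$ and $t:=3\theta/(1+2\theta)\le1$, this becomes
$$\mathbb E\,Y\bigl(g(Y)+t\Delta g(Y)\bigr)=V\,\mathbb E\bigl(\Delta g(Y)+\zeta g(Y+1)\bigr).\tag{5.7}$$
Put $\delta:=\|\zeta\|_2$. By (5.6), $\delta\sqrt V=O((np^2)^{-1/2})=O(n^{-0.16})$. Taking $g(y)=y$ in (5.7) gives $\|Y\|_2=O(\sqrt V)$.

Next let $\mathcal N$ be normal with mean $0$ and variance $V$, and take
$$g(y):=\begin{cases}\exp(y^2/2V)\,\mathbb P(\mathcal N>y),&y\ge1,\\-\exp(y^2/2V)\,\mathbb P(\mathcal N\le y),&y\le0.\end{cases}$$
On each branch, $g'=yg/V-(2\pi V)^{-1/2}$. Also $g=O(1)$, $g'=O(V^{-1/2})$ and $g''=O(1/V)$. Hence $y\Delta g(y)=O(|y|/\sqrt V)$ for integer $y$, and
$$\Delta g(y)-yg(y)/V=\mathbf 1_{y=0}(1+O(V^{-1/2}))-(2\pi V)^{-1/2}+O(1/V).$$
Now (5.7) gives
$$\mathbb P(Y=0)(1+O(V^{-1/2}))=(2\pi V)^{-1/2}+O(1/V+\delta).$$
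Since $V=\Omega(\sqrt n)$, the lemma follows. ∎

## 6 Proofs of Main Results

### 6.1 Framework

We first deduce Theorem 4.1 from Theorem 4.2. Let $\beta(J)$ be the largest size of an independent set of $J$ consisting of points of degree one or two.

**Lemma 6.1.** *For fixed $J$ with at least two edges,*

*(i) $\kappa(J)=O(n^{-c})$;*

*(ii) $\kappa(J)=O(n^{-c\beta(J)})$.*

*Proof.* (i) We have $np^2=\Omega(n^{0.3})$. So (3.3) and Theorem 4.2 give
$$u(H)/u(H+e)=1+(1+O(n^{-c}))\lambda np^2$$
for bounded $H$. Comparing with $H=\emptyset$ gives $u(H+e)/u(H)=(1+O(n^{-c}))p$. Now $\kappa(J)$ is the alternating sum of the logarithms of these ratios over $H\subset J-e$, and $\log p$ cancels.

(ii) Let $w_1,\dots,w_\beta$ be an independent set as in the definition, and assume $\beta\ge1$. By inclusion–exclusion within the star at each $w_i$, the number $\kappa(J)$ is a signed sum of boundedly many expressions
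$$\sum_{A\subset[\beta]}(-1)^{\beta-|A|}\log\mathbb P\bigl(w_i\in N_L(U_i)\text{ for all }i\in A\;\big|\;H\subset L\bigr).$$
Here $H\subset J$ avoids all the $w_i$, and $U_i$ is a non-empty set of neighbours of $w_i$ in $J$.

Choose disjoint sets $W_i$ of size $\Omega(n)$ outside $J$, and put
$$Y_i:=\frac{|N_L(U_i)\cap W_i|}{p^{|U_i|}|W_i|}-1.$$
By symmetry, the probability above equals
$$\prod_{i\in A}p^{|U_i|}\cdot\mathbb E\Bigl(\prod_{i\in A}(1+Y_i)\;\Big|\;H\subset L\Bigr).$$
The first factor contributes nothing to the alternating sum when $\beta\ge2$, and the case $\beta=1$ follows from (i). As a function of $A$, the second factor has coefficient $\mathbb E(\prod_{i\in B}Y_i\mid H\subset L)$ at $B$. This is $O(n^{-c|B|})$, because $Y_i=O(n^{-c})$ w.o.p. and $|Y_i|\le n$ always. Apply (3.5) with $\Psi(z)=\log(1+z)$. ∎

*Proof of Theorem 4.1.* For $\delta\ge c$, consider the assertion
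$$\kappa(J)=O\bigl(n^{-\min\{v(J)-2,\,\delta\}}\bigr)\quad\text{for every fixed }J\text{ with }v(J)\ge3.\tag{$A_\delta$}$$
Lemma 6.1(i) gives $(A_c)$. It suffices to show that $(A_\delta)$ implies $(A_{\delta+c})$.

Put $\omega:=v(J)-2$, choose $e\in J$, and consider (3.7). Let $K$ be $e$ or a triple through $e$, and let $H'\subset J^\circ\setminus K$ be non-empty with $i$ points outside $K$. Then $i\ge1$. Adding a non-empty subgraph of $K$ to $H'$ gives a graph with at least $i+2$ points. So by (3.6) and $(A_\delta)$, the coefficient of $\log\rho(\cdot,K)$ at $H'$ is $O(n^{-\min\{i,\delta\}})$.

In the first two terms of (3.7), a cover of $J^\circ$ by two or more sets has $\sum i\ge\omega$. It therefore contributes $O(n^{-\min\{\omega,\delta+c\}})$. For inner $T$, the graph $J^\circ\setminus T$ has $\omega-1$ points outside $T$. So the inner terms are $O(n^{-1-\min\{\omega-1,\delta\}})$. The correction from the factor $1-\omega x$ is no larger. By (3.8),
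$$|\kappa(J)|\le\sum_{J'}|\kappa(J')|+O\bigl(n^{-\min\{\omega,\delta+c\}}\bigr).\tag{6.1}$$

We iterate (6.1), choosing $e$ as follows. Let $I$ be a set attaining $\beta(J)$.

- If some edge avoids $I$, take it as $e$. In every successor the new point can be added to $I$, so $\beta(J')\ge\beta(J)+1$.
- Otherwise every edge meets $I$, so $v(J)\le3\beta(J)$. Take any $e$. Replacing its end in $I$ by the new point shows that $\beta(J')\ge\beta(J)$.

Each step adds a point, so by induction $\beta\ge t/3$ after $t$ steps. After $\lceil3(\delta+c)/c\rceil$ steps, Lemma 6.1(ii) bounds all remaining terms by $O(n^{-\delta-c})$. This proves $(A_{\delta+c})$. ∎

It remains to prove Theorem 4.2. Section 6.2 gives concentration at small fugacity in any host graph. Section 6.3 locates the means in typical host graphs. Section 6.4 reduces the general case to this one by thinning.

### 6.2 Concentration

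**Lemma 6.2.** *For any $G$, any $\lambda\le1/4$ and any function $f$,*
$$\operatorname{Var}f\le2\,\mathcal E(f),\qquad \mathcal E(f):=\mathbb E\sum_{T\in S}(f(S)-f(S-T))^2.$$

*Proof.* Write $g_T(S):=f(S+T)-f(S)$ for $T\subset L$, so that $\mathcal E(f)=\lambda\,\mathbb E\sum_{T\subset L}g_T^2$. The generator
$$\mathcal L_Gf(S):=\lambda\sum_{T\subset L}g_T(S)+\sum_{T\in S}(f(S-T)-f(S))$$
is irreducible and reversible, with Dirichlet form $\mathcal E$. Write $T'\sim T$ if the triples share an edge, including the case $T'=T$. For $T\subset L$, subtracting term by term gives
$$\mathcal L_Gf(S+T)-\mathcal L_Gf(S)=\mathcal L_{G-T}\,g_T(S)-g_T(S)-\lambda\sum_{T'\subset L,\;T'\sim T}g_{T'}(S).$$
Multiply by $-\lambda g_T$, sum over $T\subset L$, and take expectations. The left side becomes $\mathbb E(\mathcal L_Gf)^2$. Given $T\subset L$, the system has law $\mathbb P_{G-T,\lambda}$, so the first term on the right contributes a non-negative amount. Two distinct triples share at most one edge, so
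$$\sum_{T\sim T'}g_Tg_{T'}=\sum_e\Bigl(\sum_{T\ni e}g_T\Bigr)^2-2\sum_Tg_T^2\ \ge\ -2\sum_Tg_T^2,$$
where all triples range over the triangles of $L$. Hence $\mathbb E(\mathcal L_Gf)^2\ge(1-2\lambda)\mathcal E(f)$. Applied to eigenfunctions, this shows that the spectral gap is at least $1-2\lambda$. ∎

**Lemma 6.3.** *Let $\lambda\le1/4$. Suppose that removing a triple changes $f$ by at most $2$. Let $\Gamma(S)$ count the triples of $S$ whose removal changes $f$, and suppose that w.o.p. $\Gamma\le\gamma$, where $\gamma\ge1$. Then for fixed $\varepsilon>0$, w.o.p. $|f-\mathbb Ef|\le n^\varepsilon\sqrt\gamma$.*

*Proof.* Let $g:=f-\mathbb Ef$. Since $\Gamma\le n^2$ always, $\|\Gamma\|_k=O(\gamma)$ for fixed $k$. Lemma 6.2 applied to $g^k$, followed by Hölder's inequality, gives
$$\mathbb Eg^{2k}\le(\mathbb Eg^k)^2+O\bigl(\gamma(1+\|g\|_{2k})^{2k-2}\bigr).$$
Starting from $\mathbb Eg=0$, induction over $k=1,2,4,\dots$ gives $\|g\|_{2k}=O(\sqrt\gamma)$. Apply Markov's inequality. ∎

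### 6.3 Typical host graphs

Let $n^{-0.03}\le q\le1$. Call $G$ *$q$-typical* if
$$|N_G(U)|=(1\pm n^{-0.01})q^{|U|}n\quad\text{whenever }1\le|U|\le4.$$
For a function $h$ on the edges of $G$, let $\|h\|$ be its maximum absolute value. Let $B_{vw}$ be the average of $h_{vz}$ over $z\in N_G(v,w)$.

**Lemma 6.4.** *Let $G$ be $q$-typical, let $n$ be large, and let $0\le t\le1$. If $|h_{vw}+t(B_{vw}+B_{wv})|\le\delta$ for all $vw\in G$, then $\|h\|=O(\delta)$.*

*Proof.* Write $N=N_G$, with $N(\emptyset)=[n]$. Let $\approx$ denote equality up to $O(\delta+n^{-0.01}\|h\|)$. Let $s_v$ be the average of $h_{vz}$ over $z\in N(v)$.

Take $|U|\le2$ and $v\notin U$, and average $B_{vw}$ over $w\in N(U\cup\{v\})$. By typicality, each $h_{vz}$ with $z\notin U$ receives weight $(1+O(n^{-0.01}))/(qn)$. The at most two remaining terms have weight $O(1/(q^2n))$. Hence
$$\operatorname*{avg}_{w\in N(U\cup\{v\})}B_{vw}\approx s_v.\tag{6.2}$$

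For $|U|,|U'|\le2$, let $h(U,U')$ be the average of $h_{vw}$ over the edges $(v,w)\in N(U)\times N(U')$. Let $s(U)$ be the average of $s_v$ over $N(U)$. By typicality, both ends of a random such edge are within total variation distance $O(n^{-0.01})$ of uniform. So $h(U,\emptyset)\approx s(U)$. Averaging the hypothesis and using (6.2) gives
$$h(U,U')+t(s(U)+s(U'))\approx0.$$
Taking $U=U'=\emptyset$ gives $s(\emptyset)\approx0$. Then $U'=\emptyset$ gives $s(U)\approx0$. Hence $h(U,U')\approx0$ in general.

Finally, fix $v$ and a set $U\not\ni v$ with $|U|\le1$. Average the hypothesis over $w\in N(U\cup\{v\})$. The terms $B_{wv}$ average to $\approx h(U\cup\{v\},\{v\})\approx0$, so
$$\operatorname*{avg}_{w\in N(U\cup\{v\})}h_{vw}+ts_v\approx0.$$
With $U=\emptyset$ this gives $s_v\approx0$. With $U=\{z\}$ it then gives $B_{vz}\approx0$. The hypothesis now yields $\|h\|=O(\delta+n^{-0.01}\|h\|)$, as required. ∎

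**Lemma 6.5.** *Let $G$ be $q$-typical and $0<\lambda\le n^{-0.009}$. Let $r\in(0,1)$ solve $1-r=\lambda nq^2r^3$. For any $U,W\subset[n]$ with $|U|\in\{1,2\}$, w.o.p. under $\mathbb P_{G,\lambda}$,*
$$|N_L(U)\cap W|=r^{|U|}|N_G(U)\cap W|+O\bigl(n^{-c}(qr)^{|U|}n\bigr).$$

*Proof.* Considering $r\ge1/2$ and $r<1/2$ separately gives
$$r=\Omega(n^{-1/3}),\qquad nq^2r^3=\Omega(n^{0.009}).$$
Write $u(e)=r(1+h_e)$, and suppose for now that $\|h\|\le1/2$.

By Lemma 6.3 with $\gamma=n$, each $|N_L(v)\cap W|$ is w.o.p. within $n^{0.51}$ of its mean. Since $nq^2r=\Omega(n^{0.6})$, it follows that w.o.p. $|N_L(v)\cap N_G(w)|=O(nq^2r)$ for all $v\ne w$.

Now consider $f=|N_L(v,w)\cap W|$. A triple whose removal changes $f$ contains $v$ or $w$. If it contains $v$ but not $w$, then it also contains a point of $N_L(w)\cap N_G(v)$. Different triples through $v$ contain different such points. So Lemma 6.3 applies with $\gamma=O(nq^2r)$ and $\varepsilon=0.0005$. It gives, w.o.p.,
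$$f=\mathbb Ef+O(n^{-c}nq^2r^2).\tag{6.3}$$

We insert this into (3.3) and use $\lambda nq^2r^2\le1/r$. For bounded $H$ and $e=vw\in G-H$, we get
$$\frac{u(H)}{u(H+e)}=1+\lambda\,\mathbb E|N_L(v,w)|+O(n^{-c}/r).\tag{6.4}$$
Comparing $H=\emptyset$ with $H=\{e'\}$ gives $u(e+e')=(1+O(n^{-c}))u(e)u(e')$ for distinct edges. Therefore
$$\mathbb Ef=(1+O(n^{-c}))\sum_{z\in N_G(v,w)\cap W}u(vz)u(wz).\tag{6.5}$$
Substitute (6.5) into (6.4) with $H=\emptyset$, and multiply by $r$:
$$\frac1{1+h_{vw}}=r+(1-r)\operatorname*{avg}_{z\in N_G(v,w)}(1+h_{vz})(1+h_{wz})+O(n^{-c}).$$
Thus $h_{vw}+(1-r)(B_{vw}+B_{wv})=O(\|h\|^2+n^{-c})$. By Lemma 6.4, there is an absolute constant $C\ge1$ such that
$$\|h\|\le C(\|h\|^2+n^{-c})\quad\text{whenever }\|h\|\le1/2.$$

For large $n$, this excludes the value $\|h\|=1/(2C)$. For fixed $G$, the quantity $\|h\|$ is continuous in $\lambda$ and tends to $0$ as $\lambda\to0$. It therefore stays below $1/(2C)$ throughout the range, and so $\|h\|\le2Cn^{-c}$. The lemma now follows from the concentration of the degrees, (6.3) and (6.5). ∎

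### 6.4 Thinning

*Proof of Theorem 4.2.* For $\lambda\le n^{-0.009}$, apply Lemma 6.5 with $G=K_n$ and $q=1$. Taking the expected degree shows that $p=(1+O(n^{-c}))r$, which gives the theorem in this range.

Now let $n^{-0.009}\le\lambda\le n^{0.021}$. The size $|S|$ is stochastically increasing in $\lambda$. By the case $\lambda=n^{-0.009}$, w.o.p. $|L|\le n^{1.67}$.

We next bound the degrees of $L$. Condition on $|L|=\ell\le n^{1.67}$, so that $S$ is uniform. Fix a point $v$, and let $A_d$ count the systems in which $v$ has degree $d$ in the leave. In such a system, at least $\binom d2-\ell$ pairs $yz$ inside $N_L(v)$ are covered by some triple $\{y,z,w\}$. Replacing that triple by $\{y,z,v\}$ preserves $\ell$ and lowers the degree of $v$ by two.

To reverse this operation, one chooses a triple $\{v,y,z\}$ of the system and a point $w\in N_L(y,z)$. There are at most $\sum_y|N_L(y)|=2\ell$ choices. Hence
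$$\Bigl(\tbinom d2-\ell\Bigr)A_d\le2\ell A_{d-2},$$
and so $A_d\le A_{d-2}/2$ for $d\ge4n^{0.835}+1$. It follows that w.o.p. all degrees of $L$ are at most $n^{0.84}$.

Put $q:=n^{-0.03}$. Form $S'$ by retaining each triple of $S$ independently with probability $1-q$, and let $G:=L(S')$. With $S'':=S\setminus S'$, the joint law of $(S',S'')$ is proportional to
$$(\lambda(1-q))^{|S'|}(\lambda q)^{|S''|}.$$
So given $S'$, the system $S''$ has law $\mathbb P_{G,\lambda q}$. Its leave in $G$ is $L(S)$, and $\lambda q\le n^{-0.009}$.

To see that $G$ is typical, condition instead on $S$, with the degree bound above. Let $1\le|U|\le4$. For all but $O(n^{0.84})$ points $w$, the pairs joining $w$ to $U$ are covered by distinct triples of $S$. Each such $w$ lies in $N_G(U)$ with probability exactly $q^{|U|}$.

For any set $W$, the number $|N_G(U)\cap W|$ depends on at most $2n$ of the independent choices, and each choice changes it by at most $2$. By the bounded differences inequality, w.o.p.
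$$|N_G(U)\cap W|=q^{|U|}|W|+O(n^{0.84}).$$
Since $q^4n=n^{0.88}$, the graph $G$ is w.o.p. $q$-typical.

Now condition on $S'$ and apply Lemma 6.5 with fugacity $\lambda q$. For $|W|=\Omega(n)$ and $|U|\in\{1,2\}$, we get, w.o.p.,
$$|N_L(U)\cap W|=(1+O(n^{-c}))(qr)^{|U|}|W|,\qquad\text{where }1-r=\lambda n(qr)^3.$$
Here $r$ is deterministic, and $r=o(1)$ because $\lambda nq^3\to\infty$. Taking the expected degree gives $p=(1+O(n^{-c}))qr=\Theta((\lambda n)^{-1/3})$. ∎

This completes the proofs of Theorems 4.1 and 4.2, and hence of Theorems 2.1 and 2.2.

## References

[AK] A. S. Asratian, N. N. Kuzjurin, On the number of partial Steiner systems, *J. Combin. Des.* 8 (2000).

[BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, *J. Funct. Anal.* 232 (2006).

[BKS] M. Bayati, J. H. Kim, A. Saberi, A sequential algorithm for generating random graphs, *Algorithmica* 58 (2010).

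[CCYZ] X. Chen, Z. Chen, Y. Yin, X. Zhang, Rapid mixing on random regular graphs beyond uniqueness, preprint (2025).

[CFYZ] X. Chen, W. Feng, Y. Yin, X. Zhang, Rapid mixing of Glauber dynamics via spectral independence for all degrees, *FOCS* (2021).

[GM] C. D. Godsil, B. D. McKay, Asymptotic enumeration of Latin rectangles, *J. Combin. Theory Ser. B* 48 (1990).

[GP] D. A. Grable, K. T. Phelps, Random methods in design theory: a survey, *J. Combin. Des.* 4 (1996).

[HÖ] D. Heinlein, P. R. J. Östergård, Enumerating Steiner triple systems, *J. Combin. Des.* 31 (2023).

[Ke1] P. Keevash, Counting designs, *J. Eur. Math. Soc.* 20 (2018).

[Ke2] P. Keevash, The terminal leave in random greedy hypergraph matching, arXiv:2610.20414.

[KÖ] P. Kaski, P. R. J. Östergård, The Steiner triple systems of order 19, *Math. Comp.* 73 (2004).

[KVV] I. Kryven, R. Versendaal, M. de Vries, Unified framework for asymptotically uniform iterative construction of generalised random graphs with local constraints, arXiv:2608.07239.

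[Kw] M. Kwan, Almost all Steiner triple systems have perfect matchings, *Proc. London Math. Soc.* 121 (2020).

[Li] E. Li, The Godsil–McKay asymptotic for Latin rectangles in the sublinear range of Erdős Problem 725, arXiv:2608.01671.

[LL] N. Linial, Z. Luria, An upper bound on the number of Steiner triple systems, *Random Structures Algorithms* 43 (2013).

[LW] A. Liebenau, N. Wormald, Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, *J. Eur. Math. Soc.* 26 (2024).

[MT] B. D. McKay, F. Tian, Asymptotic enumeration of linear hypergraphs with given number of vertices and edges, *Adv. in Appl. Math.* 115 (2020).

[St] D. R. Stinson, Hill-climbing algorithms for the construction of combinatorial designs, *Ann. Discrete Math.* 26 (1985).

[Wi] R. M. Wilson, Nonisomorphic Steiner triple systems, *Math. Z.* 135 (1974).

[Zh] R.-R. Zhang, Asymptotic linearity of binomial random hypergraphs via cluster expansion under graph-dependence, *Adv. in Appl. Math.* 139 (2022).
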